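\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sph}{\widehat{\mathbb{C}}}
\newcommand{\cir}{\widehat{\mathbb{R}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

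\begin{document}

\title[Rectifiable curves and rational maps]{Rigidity of invariant
measures along rectifiable curves for arbitrary rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an ergodic measure with positive Lyapunov exponent for a
rational map, other than a Latt\`es map, is absolutely continuous, or
lives on finitely many periodic real algebraic curves, or lives on a
purely unrectifiable set. Nothing is assumed about the critical orbits.
It follows that, if the map has no such periodic curve, then at almost
every point of any rectifiable curve either the orbit is dense in the
sphere or the derivative does not grow exponentially. The proof uses
shearing for an analogue of the horocycle flow, and a finiteness theorem
for algebraic curves of genus at most one.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a rational map of degree $D\geq 2$ on the Riemann sphere
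$\sph$, and let $J$ be its Julia set. A theorem of Fatou \cite{Fa} says
that if $J$ is a Jordan curve, then either it is a circle, or it has no
tangent at a dense set of points.

Hamilton \cite{Ha} showed that in the second case $J$ is nowhere
rectifiable. Eremenko and van Strien \cite{ES} proved that a Julia set
contained in a smooth curve is contained in a circle. Results of this
kind for H\'enon maps were obtained by Cantat and Dujardin \cite{CD}.
In all of them the regularity is imposed on the Julia set itself, or on
a slice of it. One would like to know more generally when a Julia set,
which may have dimension two, can meet a rectifiable curve in a set of
positive length, and how the points of such a curve move.

There is an algebraic source of examples. Let $\cir=\R\cup\{\infty\}$.
We call $\pi(\cir)$ a \emph{real curve of $f$} if $\pi$ is a nonconstant
rational map and
\begin{equation}\label{eq:semi}
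 f^k\circ\pi=\pi\circ g
\end{equation}
for some $k\geq1$ and some rational map $g$ with real coefficients.
Such curves need not be circles. Eremenko \cite{Er} derived
\eqref{eq:semi}, for $f$ not a Latt\`es map, from the existence of an
invariant analytic Jordan curve in $J$ which contains a repelling
periodic point and on which $f$ is not a homeomorphism. In this article
we deal with curves which are neither invariant nor analytic.

Put
\[
 \bar\chi(x)=\limsup_{n\to\infty}\frac1n\log\norm{Df^n(x)},\qquad
 J_+=\{x:\bar\chi(x)>0\}\subset J.
\]
A Borel set is \emph{purely unrectifiable} if it meets every rectifiable
curve in a set of length zero. On a curve, `almost every' refers to
length.

\begin{theorem}\label{thm:curve}
Let $f$ be a rational map which is not a Latt\`es map. Suppose that $J_+$
meets each real curve of $f$ in a set of length zero. Then on any
rectifiable curve almost every point of $J_+$ has a dense orbit in
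$\sph$. In particular, if $J\neq\sph$ then $J_+$ is purely unrectifiable.
\end{theorem}

The hypothesis is clearly necessary for the last assertion. One says
that $f$ is a \emph{topological Collet--Eckmann map} if there exist
$\lambda>1$ and $r>0$ such that for $x\in J$ and $n\geq1$ every component
of $f^{-n}(B(x,r))$ has diameter at most $\lambda^{-n}$; see \cite{PRS}
for equivalent conditions. For these maps density can be improved to
equidistribution.

\begin{theorem}\label{thm:equi}
Let $f$ be a topological Collet--Eckmann map with $J=\sph$ which is not a
Latt\`es map and has no real curve. Then for almost every point $x$ of
any rectifiable curve,
\[
 \frac1N\sum_{n<N}\delta_{f^n(x)}\longrightarrow m_f
 \quad\text{as $N\to\infty$},
\]
where $m_f$ is the invariant probability measure which is absolutely
continuous with respect to area.
\end{theorem}

The existence and uniqueness of $m_f$ are proved in \cite{PRL}.
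Theorem~\ref{thm:equi} is a counterpart for rational maps of Shah's
theorem \cite{Sh1} on curves moving under the geodesic flow of a
hyperbolic manifold. That theorem rests on Ratner's classification
\cite{Ra} of measures invariant under unipotent flows. Our main result is
a classification which plays this role for every rational map other than
a Latt\`es map. We call a finite invariant measure \emph{expanding} if it
is carried by $J_+$.

\begin{theorem}\label{thm:main}
Let $f$ be a rational map which is not a Latt\`es map. There exists a
finite union $\cC$ of real curves of $f$, possibly empty, such that every
expanding measure is a sum of invariant measures
\[
 m_0+m_1+m_2,
\]
where $m_0$ is carried by a purely unrectifiable set, $m_1$ is carried by
$\cC$ and is absolutely continuous with respect to length, and $m_2$ is
absolutely continuous with respect to area.
\end{theorem}

\subsubsection{Notation}
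We use the metric $\abs{dz}/(1+\abs z^2)$ on $\sph$, and put
$\Lambda=\max\norm{Df}$ and $\D_L=\{z\in\C:\abs z<L\}$. For a nonzero
tangent vector $v$ at $x\in\sph$, let $\iota_v:\C\to\sph$ be the map
$z\mapsto\abs vz$ followed by the rotation of $\sph$ for which
$\iota_v(0)=x$ and $\iota_v'(0)=v$. We write $x_n=f^n(x)$.

An invariant measure $m$ lifts to a measure $\hat m$ on the space of full
orbits $\hat x=(x_j)_{j\in\Z}$, invariant under the shift $\hat f$. If $m$
is expanding then Pesin theory \cite[\S11.2]{PU}, applied to its ergodic
components, gives the following.
\begin{itemize}
\item[(P)] For $\hat m$-almost every $\hat x$ there exists $r(\hat x)>0$
such that each $f^n$ has an inverse branch on $B(x_0,r(\hat x))$ sending
$x_0$ to $x_{-n}$. The images of these branches have diameters which are
at most $1/10$ and tend to $0$.
\end{itemize}

\subsection{Sketch of the proof of Theorem~\ref{thm:main}}
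Suppose that $m$ is expanding and singular, and that it vanishes on
purely unrectifiable sets. Then $m$ is a superposition of length measures
on curves, all tangent to an invariant line field $V$. To a typical full
orbit and a vector $v\in V(x_0)$ one attaches a meromorphic function
$\psi_0$ with $\psi_0'(0)=v$ which linearizes the backward dynamics; it
parametrizes a leaf of the lamination of Lyubich and Minsky \cite{LM}.
Real translations in the variable of $\psi_0$ act as a horocycle flow.
By sliding the base point along the curves, we see that this flow
preserves a measure built from $m$.

Now take two typical pasts of the same point. If the two arcs
$\psi_0(\R)$ through that point were different, then their magnifications
would drift apart slowly. Ratner's shearing argument would give
invariance under imaginary translations, which is impossible as $m$ is
singular. So the arcs coincide.

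In a homogeneous space one would now be on an orbit of a closed subgroup.
Our substitute for this is Proposition~\ref{prop:unique}: an arc
$\psi_0(\R)$ which is not algebraic determines the whole past. If the
arcs are not algebraic, then $m$ has zero entropy and hence dimension
zero, which is absurd. If they are algebraic, recurrence shows that they
lie on real curves.

\subsection{Remarks on the hypotheses}
Latt\`es maps have to be excluded: for multiplication by $3$ on
$\C/\Z[i]$, consider the product of the Cantor measure and the Lebesgue
measure. Positivity of the exponent is also needed, since $J$ may contain
the smooth boundary of a Siegel disc \cite{ABC}. We prove nothing about
points of exponent zero.

If \eqref{eq:semi} holds, choose a repelling periodic point $z$ of $g$
such that $z$ and $\bar z$ are not critical for $\pi$. Then $\pi(z)$ and
$\pi(\bar z)$ are fixed points of an iterate of $f$ with complex conjugate
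multipliers. Hence the maps having a real curve form a null set among the
maps of degree $D$. On the other hand, Collet--Eckmann maps with $J=\sph$
form a set of positive measure \cite{As}, so Theorem~\ref{thm:equi}
applies to a set of maps of positive measure.

The first two theorems are deduced in \S\ref{sec:deduction}. The proof of
Theorem~\ref{thm:main} occupies \S\S\ref{sec:unique}--\ref{sec:shear}.

\section{Deduction of Theorems~\ref{thm:curve} and~\ref{thm:equi} from
Theorem~\ref{thm:main}}\label{sec:deduction}

\subsection{Good times}
Fix $0<r_0<\min(1/10,\diam J)$. For $\delta>0$ let $\cF_\delta$ be the set
of holomorphic maps $g:\D_2\to\sph$ such that
\[
 g(0)\in J,\qquad \diam g(\D_2)\leq r_0,\qquad \diam g(\D_1)\geq\delta.
\]
It is a compact family of nonconstant maps. We say that $n$ is
\emph{$\delta$-good} for $x\in J$ if $f^n\circ\iota_v\in\cF_\delta$ for some
vector $v$ at $x$. This condition depends only on $\abs v$.

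\begin{proposition}\label{prop:good}
Let $\gamma$ be a rectifiable curve. For almost every $x\in\gamma\cap J$
and every $\delta>0$, each limit point of the measures
\[
 \frac1N\sum_{n<N,\ n\text{ is $\delta$-good for }x}\delta_{x_n}
\]
vanishes on purely unrectifiable sets.
\end{proposition}

\begin{proof}
We may fix $\delta$, and assume that $\gamma$ is a compact $C^1$ arc
parametrized by arc length. A good time has \emph{scale} $k$ if one can
take $2^{-k}\leq\abs v<2^{1-k}$. Since $\delta\leq2\Lambda^n\abs v$, good
times $n<N$ have scales at most $C_1N$, where $C_1$ depends only on $f$
and $\delta$. Recall that for each $c>0$ one has $f^n(B(y,c))\supset J$
for all $y\in J$ and all large $n$. So only boundedly many good times
have scale below a given bound, and we may assume that $k$ is large.

Let $I$ be a dyadic interval of length $2^{-k}$. Suppose that $n<n'$ are
good times of scale $k$ for two points of $\gamma(I)$, with vectors $v$
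and $v'$. Then $\iota_v(\D_{1/4})\subset\iota_{v'}(\D_2)$. By compactness
of $\cF_\delta$, the set $f^n(\iota_v(\D_{1/4}))$ contains a ball of
definite radius centred in $J$. As $r_0<\diam J$, we get $n'-n<N_1$ for
some $N_1=N_1(f,\delta)$. Thus at most $N_1$ times are good of scale $k$
for some point of $\gamma(I)$.

Let $\eta>0$ be rational. Call $O$ \emph{$\eta$-thin} if it is a finite
union of balls from a fixed countable base, and some neighbourhood $O'$
of its closure satisfies
\[
 \abs{\{u\in[-1,1]:g(u)\in O'\}}\leq\eta,\qquad\forall g\in\cF_\delta.
\]
A compact purely unrectifiable set $\Sigma$ lies in an $\eta$-thin set.
For otherwise, by compactness and Fatou's lemma, some $g\in\cF_\delta$
would map a subset of $[-1,1]$ of positive measure into $\Sigma$.

Fix an $\eta$-thin set $O$. Let $A_k$ be the set of $s$ for which
$\gamma(s)$ has a good time $n$ of scale $k$ with $f^n(\gamma(s))\in O$.
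If $n$ is good of scale $k$ at $s_0\in I$, take $v=\abs v\gamma'(s_0)$ and
$g=f^n\circ\iota_v$. Then
\[
 f^n(\gamma(s))=g\bigl((s-s_0)/\abs v+o(1)\bigr),\qquad s\in I,
\]
uniformly as $k\to\infty$. By equicontinuity of $\cF_\delta$ there exists
$k_0$ such that, for large $k$, the set $A_k$ is contained in a union
$A_k'$ of dyadic intervals of length $2^{-k-k_0}$ with
$\abs{A_k'\cap I}\leq2N_1\eta\abs I$ for every $I$. We apply the strong law
for bounded martingale differences along each residue class modulo $k_0$,
and obtain
\[
 \limsup_{K\to\infty}\frac1K\sum_{k\leq K}1_{A_k'}(s)\leq2N_1\eta
 \quad\text{for almost every $s$}.
\]
For such $s$, every limit point in the statement gives mass at most
$2C_1N_1^2\eta$ to $O$. There are only countably many pairs $(\eta,O)$,
and the proposition follows by inner regularity.
\end{proof}

\subsection{Abundance of good times}
The next lemma is modelled on the count of `geometric times' by Burguet
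\cite{Bu}.

\begin{lemma}\label{lem:times}
Given $a>0$ there exist $\epsilon,\delta>0$ and a set of length zero,
outside which the following holds. If $\bar\chi(x)>a$, then there is a set
$H(x)$ of $\delta$-good times for $x$, of upper density at least
$\epsilon$, such that
\begin{equation}\label{eq:between}
 \norm{Df^{n-k}(x_k)}\geq e^{\epsilon(n-k)}
 \quad\text{for all $k<n$ in $H(x)$}.
\end{equation}
\end{lemma}

\begin{proof}
Let $d(x)$ be the distance from $x$ to the critical set, and let
$0<\epsilon<1/10$. Implied constants depend only on $f$. By Taylor's
formula there is $c\asymp\epsilon$ such that on $B(x,100c\,d(x))$ the map
$f$ multiplies all distances by a factor between
$e^{-\epsilon}\norm{Df(x)}$ and $e^{\epsilon}\norm{Df(x)}$. Choose
$r\leq r_0/2$ so small that $r\norm{Df}\leq c\,d$ everywhere. Since no
critical point in $J$ is periodic, we may also arrange that an orbit in
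$J$ visits $\{c\,d<r\}$ at most $\epsilon N+O(1)$ times in $N$ steps.

For $x\in J$ whose orbit has no critical point, define
\[
 R_0=r,\qquad R_n'=\min(R_n,c\,d(x_n)),\qquad
 R_{n+1}=\min\bigl(r,e^{-\epsilon}\norm{Df(x_n)}R_n'\bigr),
\]
and $H(x)=\{n:R_n=r\}$. Then \eqref{eq:between} is immediate. By
induction $f^n$ has an inverse branch $B(x_n,R_n)\to B(x,r)$ sending $x_n$
to $x$. By Koebe's theorem the times in $H(x)$ are $\delta$-good, for some
$\delta\asymp r$.

Let $E_N$ be the set of such $x$ with $\norm{Df^N(x)}\geq e^{aN}$ and
$\#(H(x)\cap[0,N))\leq\epsilon N$. It is enough to show that
$\limsup E_N$ has length zero.

Let $N$ be large and $x\in E_N$. Call $n<N$ \emph{critical} if
$R_n'<R_n$. Let $0=t_0<t_1<\cdots$ be the times below $N$ which are
critical, or belong to $H(x)$, or are multiples of
$\lfloor1/\epsilon\rfloor$. There are at most $5\epsilon N$ of them. Put
$k_i=\lceil-\log R_{t_i}'\rceil$. We have
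\[
 e^{-\epsilon}\min(1,\norm{Df(x_n)})\min(1,\norm{Df(x_{n+1})})
 \leq R_{n+1}'/R_n'\leq\Lambda
\]
and $\prod_{n<N}\min(1,\norm{Df(x_n)})\geq\Lambda^{-N}$. So the sequence
$\log r,\log R_0',\dots,\log R_{N-1}'$ has total variation $O(N)$. Hence
there are $\exp(O(\epsilon\log(1/\epsilon))N)$ possibilities for the list
consisting of the $t_i$, the critical times and the $k_i$. Fix this list.

For each $k$ fix a partition $\cQ_k$ of $\sph$ into cells of diameter at
most $e^{-k}$, such that a ball of radius $Ke^{-k}$, $K\geq1$, meets
$O(K^2)$ cells. Suppose that $x,y\in E_N$ have the given list, and that
$x_{t_i}$ and $y_{t_i}$ lie in the same cell of $\cQ_{k_i}$. With the radii
of $x$, we get by induction
\begin{equation}\label{eq:shadow}
 \dist(x_n,y_n)\leq e^{2\epsilon(n-t_i)}R_n'<100c\,d(x_n)
\end{equation}
for $t_i\leq n<t_{i+1}$, or for $t_i\leq n<N$ if $t_i$ is the last time.
At $n=t_{i+1}$ the distance is at most $100\Lambda R_n$. So if $t_{i+1}$ is
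not critical, the cell at time $t_i$ leaves $O(1)$ choices for the cell of
$\cQ_{k_{i+1}}$ at time $t_{i+1}$. If it is critical, then
$d(x_{t_{i+1}})\leq e^{1-k_{i+1}}/c$, which leaves $O(\epsilon^{-2})$
choices. The number of choices at time $0$ is bounded independently of
$N$.

Thus $E_N$ splits into $\exp(O(\epsilon\log(1/\epsilon))N)$ classes of
points having the same list and the same cells. By \eqref{eq:shadow} and
the choice of $c$, each class has diameter at most $2e^{-(a-\epsilon)N}$.
For small $\epsilon$ the sum of all these diameters over all $N$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
Almost every $x\in\gamma\cap J_+$ satisfies the conclusions of
Proposition~\ref{prop:good} and, for some rational $a$, of
Lemma~\ref{lem:times}. Let $b\in\{0,1\}^{\N}$ be the indicator of $H(x)$.
The empirical measures of $(x,b)$ under the product of $f$ and the shift
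have a limit point $M$ with $M(\{b_0=1\})>0$. Let $m$ and $m'$ be the
projections to $\sph$ of $M$ and of its restriction to $\{b_0=1\}$.

By \eqref{eq:between}, if $(y,b)$ is in the support of $M$ and
$b_0=b_n=1$, then $\norm{Df^n(y)}\geq e^{\epsilon n}$. So by recurrence
$m'$ is carried by $J_+$. By Proposition~\ref{prop:good} it vanishes on
purely unrectifiable sets, and in particular on $\cC\cap J_+$. Since
$0\neq m'\leq m|_{J_+}$, the part $m_2$ of $m|_{J_+}$ given by
Theorem~\ref{thm:main} is nonzero.

The support $K\subset J$ of $m_2$ is forward invariant and lies in the
closure of the orbit of $x$. By (P) and recurrence, there is a Lebesgue
density point $y$ of $K$ such that, for infinitely many $n$, a ball of
fixed radius about $y_n$ pulls back univalently to $y$, with
$\norm{Df^n(y)}\to\infty$. By Koebe's theorem $K$ contains a ball. Hence
$K=J=\sph$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
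We use the argument of \cite{PR} to show that most times are good.
Decreasing $r$, we may assume that $r\leq r_0/2$ and that all components
of preimages of balls of radius $r$ are topological discs of diameter at
most $1/10$. Let $q(n)$ be the number of $j<n$ for which the component of
$f^{-(n-j)}(B(x_n,r))$ containing $x_j$ contains a critical point $c$. For
such $j$ we have $\dist(x_j,c)\leq\lambda^{-(n-j)}$. By
\cite[Lemma~2.3]{DPU}, for each critical point $c\in J$ the sum
$\sum_{j<N}\log^+(1/\dist(x_j,c))$, with at most one term omitted, is
$O(N)$. Therefore $\sum_{n<N}q(n)\leq QN$ for a constant $Q$.

Suppose that $q(n)\leq M$. Let $W$ and $W'$ be the components containing
$x$ of the preimages under $f^n$ of $B(x_n,r)$ and $B(x_n,\delta)$. The
degree of $f^n$ on $W$ is at most $D^M$. So if $\delta=\delta(M)$ is small,
then $W'$ is surrounded in $W$ by an annulus of large modulus, and
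$W'\subset\iota_v(\D_1)\subset\iota_v(\D_2)\subset W$ for some $v$. Thus the
$\delta$-good times have lower density at least $1-Q/M$.

As $M$ is arbitrary, Proposition~\ref{prop:good} shows that for almost
every $x\in\gamma$ each limit point $m$ of the empirical measures vanishes
on purely unrectifiable sets. All invariant measures on the Julia set of a
topological Collet--Eckmann map are expanding \cite{PRS}. By
Theorem~\ref{thm:main}, $m$ is absolutely continuous, and so $m=m_f$.
\end{proof}

\section{Curves of small genus and uniqueness of leaves}\label{sec:unique}

If $f$ is conjugate to $z^{\pm D}$ or to plus or minus a Chebyshev
polynomial, then $J$ lies in a real curve and Theorem~\ref{thm:main} is
obvious. From now on $f$ is none of these maps, and is not a Latt\`es map.

\subsection{Balanced curves}
Let $\mu_f$ be the measure of maximal entropy. Its support is $J$, it
satisfies $f^*\mu_f=D\mu_f$, and it has continuous local potentials. Hence
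its pull-back by a holomorphic map depends continuously on the map. We
need the following case of Levin's theorem on symmetries of Julia sets.

\begin{theorem}[\cite{Le}]\label{thm:levin}
Let $U$ be a disc centred at a point of $J$. Let $H_k$ be univalent maps on
$U$ with $H_k^*\mu_f=\mu_f|_U$, converging locally uniformly to a
nonconstant map. Then only finitely many of the $H_k$ are distinct. \qed
\end{theorem}

Let $g$ be another rational map of degree at least two. Let
$Z\subset\sph\times\sph$ be an irreducible algebraic curve, with
normalization $(p,q):S\to Z$. We say that $Z$ is \emph{balanced} for
$(f,g)$ if $S$ has genus at most one and $p^*\mu_f=q^*\mu_g$.

\begin{lemma}\label{lem:finite}
Only finitely many curves are balanced for $(f,g)$.
\end{lemma}

\begin{proof}
Suppose that $Z_1,Z_2,\dots$ are distinct balanced curves. Each is
parametrized by a pair of elliptic functions $(p_k,q_k)$ with common
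periods, such that $p_k^*\mu_f=q_k^*\mu_g$. After an affine change of
variable, the sum of their spherical derivatives has maximum $1$, attained
at $0$. Passing to a subsequence, $(p_k,q_k)\to(p,q)$ on $\C$, where $p$
and $q$ are not both constant and $p^*\mu_f=q^*\mu_g$. By Picard's theorem
this measure is nonzero. So neither $p$ nor $q$ is constant.

The measure has no atoms. Choose a point $z_0$ of its support which is
critical neither for $p$ nor for $q$. On a small disc about
$p(z_0)\in J$ the maps $\sigma_k=q_k\circ p_k^{-1}$ converge to a univalent
map, and $\sigma_k^*\mu_g=\mu_f$. They are distinct, as their graphs lie in
distinct irreducible curves. For a fixed large $l$, the maps
$\sigma_l^{-1}\circ\sigma_k$ on a smaller disc contradict
Theorem~\ref{thm:levin}.
\end{proof}

\begin{lemma}\label{lem:n0}
There exists $n_0$ with the following property. Let $\alpha,\beta$ be
meromorphic on a punctured disc, and let $\alpha$ have an essential
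singularity at the puncture. If $f^n\circ\alpha=f^n\circ\beta$ for some
$n$, then $f^{n_0}\circ\alpha=f^{n_0}\circ\beta$.
\end{lemma}

\begin{proof}
The image of $(\alpha,\beta)$ lies in an irreducible component $Z$ of
$\{f^n(x)=f^n(y)\}$. A holomorphic map from a punctured disc to a compact
surface of genus at least two extends to the puncture, so $Z$ has genus at
most one. On its normalization
$D^np^*\mu_f=(f^n\circ p)^*\mu_f=D^nq^*\mu_f$. Thus $Z$ is balanced for
$(f,f)$. By Lemma~\ref{lem:finite}, one $n_0$ serves for all the balanced
curves which some iterate of $f\times f$ maps into the diagonal.
\end{proof}

\subsection{Leaves}
A \emph{leaf} is a sequence $\psi=(\psi_j)_{j\in\Z}$ of meromorphic
functions on $\C$ such that $\psi_{j+1}=f\circ\psi_j$ and, for every $L$,
the function $\psi_j$ is injective on $\D_L$ for all sufficiently negative
$j$, and $\diam\psi_j(\D_L)\to0$ as $j\to-\infty$.

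For a meromorphic function $g$ put $g^\dagger(z)=\overline{g(\bar z)}$.
Define
\[
 F=f\times f^\dagger,\qquad \kappa(x,y)=(\bar y,\bar x),\qquad
 \Psi_j=(\psi_j,\psi_j^\dagger).
\]
Then $F$ commutes with $\kappa$, and
\[
 F\circ\Psi_j=\Psi_{j+1},\qquad \kappa(\Psi_j(z))=\Psi_j(\bar z).
\]
We call $\psi$ \emph{algebraic} if $\Psi_0(\C)$ lies in an algebraic curve.
Since $F$ is finite, one may replace $\Psi_0$ here by any $\Psi_j$.

\begin{proposition}\label{prop:unique}
Let $\psi$ and $\tilde\psi$ be leaves such that
$\tilde\psi_0=\psi_0\circ h$ near $0$, where $h(z)=z+O(z^2)$ has real
Taylor coefficients. If $\psi$ is not algebraic, then $\tilde\psi=\psi$.
\end{proposition}

\begin{proof}
We continue the curves $\Psi_j$ analytically as far as possible; for the
leaf of a periodic point a related construction is made in \cite{Er}.

Let $\cR$ be the set of irreducible germs of analytic curves at points of
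$\sph\times\sph$, excluding horizontal and vertical ones. Local
normalizations make $\cR$ a Hausdorff complex manifold of dimension one,
with a holomorphic map $(p,q):\cR\to\sph\times\sph$. A holomorphic map from
a connected Riemann surface to $\sph\times\sph$, with both coordinates
nonconstant, has a unique lift to $\cR$, which sends a point to the image
germ. In particular $F$ induces a holomorphic map $G:\cR\to\cR$, whose
fibres have at most $D^2$ points. Let $\ell_j:\C\to\cR$ be the lift of
$\Psi_j$, and let $S_j$ be the component containing its image. Then
$G\circ\ell_j=\ell_{j+1}$.

The surface $S_j$ is not hyperbolic. It is not compact, because $\psi$ is
not algebraic. So it is isomorphic to $\C$ or $\C^*$. For the same reason
$p$ or $q$ has an essential singularity at a puncture of $S_j$. Since
$\kappa$ acts on $S_j$, each of them has one. By Picard's theorem
$G:S_j\to S_{j+1}$ is a rational function.

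We claim that it has degree one. Suppose not. Let $n_0$ satisfy
Lemma~\ref{lem:n0} for $f$ and $f^\dagger$, and put
$A=G^{n_0}:S_{j-n_0}\to S_j$. As $\deg(G\circ A)>\deg A$, the curve
$\{G(A(z))=G(A(z'))\}$ has an irreducible component on which
$A(z)\not\equiv A(z')$. We regard $z,z'$ as nonconstant meromorphic
functions on the compact normalization of this component. Then $p\circ z$
and $p\circ z'$ are meromorphic outside a finite set, the first has an
essential singularity, and they agree after composition with $f^{n_0+1}$.
By Lemma~\ref{lem:n0} they agree after composition with $f^{n_0}$; that is,
$p\circ A\circ z=p\circ A\circ z'$. The same holds for $q$. By uniqueness
of lifts $A\circ z=A\circ z'$. This contradiction proves the claim.

For any $L$ and large $n$, the function $\psi_{-n}$ is injective on $\D_L$.
Hence so are $\ell_{-n}$ and $\ell_0=G^n\circ\ell_{-n}$. Thus $\ell_0$ is an
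injective entire function, and so it is an isomorphism from $\C$ onto
$S_0$. Since $h^\dagger=h$, we have $\tilde\Psi_0=\Psi_0\circ h$ near $0$.
Therefore $\tilde\psi$ is not algebraic, and its lift $\tilde\ell_0$ is an
isomorphism onto the same surface $S_0$. Hence
$h=\ell_0^{-1}\circ\tilde\ell_0$ is affine, and so it is the identity. Now
$\tilde\psi_0=\psi_0$. The functions $\psi_j$ are transcendental, and
Lemma~\ref{lem:n0}, applied to $\psi_{j-n_0}$ and $\tilde\psi_{j-n_0}$ near
infinity, gives $\tilde\psi_j=\psi_j$ for all $j$.
\end{proof}

We now define the set $\cC$ of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:C}
There is a finite union $\cC$ of real curves, with $f(\cC)\subset\cC$, such
that the following holds. If $\psi$ is a leaf and $\Psi_0(\C)$ lies in an
$F$-periodic curve $Z$ which is balanced for $(f,f^\dagger)$, then
$\psi_0(\R)\subset\cC$.
\end{lemma}

\begin{proof}
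Let $F^k(Z)=Z$, and let $(p,q):S\to Z$ be the normalization. Then $F^k$
lifts to a holomorphic map $g:S\to S$ with $f^k\circ p=p\circ g$. If $S$
were a torus, then $f^k$, and hence $f$, would be a Latt\`es map. So
$S\cong\sph$. The map $\kappa$ preserves $Z$. It lifts to an
antiholomorphic involution of $S$ which commutes with $g$ and fixes the
lift of $\Psi_0(\R)$ pointwise. In a suitable coordinate this involution is
complex conjugation. Then $g$ is real and $\psi_0(\R)\subset p(\cir)$. By
Lemma~\ref{lem:finite} finitely many $Z$ occur. We take for $\cC$ the union
of the real curves $f^i(p(\cir))$, $0\leq i<k$, over all of them.
\end{proof}

\section{Magnified curves and invariance under a horocycle flow}
\label{sec:flow}

In this section and the next, $m$ is an expanding probability measure
which is singular with respect to area, and which vanishes on $\cC$ and on
all purely unrectifiable sets. Our aim is to show that no such measure
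exists.

\subsection{The invariant line field}
We use the decomposability bundle of Alberti and Marchese
\cite[\S2]{AM}. It is nonzero almost everywhere for a measure which
vanishes on purely unrectifiable sets. By the theorem of De Philippis and
Rindler \cite{DR} it is a proper subspace almost everywhere for a singular
measure. For $m$ this means the following.

\begin{theorem}[\cite{AM,DR}]\label{thm:AM}
The measure $m$ is equivalent to $\int\cH^1|_{E_\alpha}\,d\alpha$ for a
measurable family $(E_\alpha)$ of one-dimensional rectifiable sets. There
is a Borel line field $V$ such that, for any such family with
$\int\cH^1|_{E_\alpha}\,d\alpha\ll m$, and for almost every $\alpha$, the
line $V(x)$ is tangent to $E_\alpha$ at $\cH^1$-almost every
$x\in E_\alpha$. \qed
\end{theorem}

If $f$ is injective on a disc $U$, then $f_*(m|_U)\leq m$. Applying the
second assertion to the family $f(E_\alpha\cap U)$, we get
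$Df(V(x))=V(f(x))$ almost everywhere.

\subsection{The leaf of a typical orbit}
Let $\Omega$ be the set of pairs $\omega=(\hat x,v)$ with
$0\neq v\in V(x_0)$. Let $v_j\in V(x_j)$ be determined by $v_0=v$ and
$Df(v_j)=v_{j+1}$. The following linearization is standard; compare
\cite[\S4]{LM}.

\begin{lemma}\label{lem:leaf}
For $\hat m$-almost every $\hat x$ and every $v$, the limits
\[
 \psi^\omega_j=\lim_{n\to\infty}f^{n+j}\circ\iota_{v_{-n}}
\]
exist on $\C$ and form a leaf, with $\psi_j^\omega(0)=x_j$ and
$(\psi_j^\omega)'(0)=v_j$.
\end{lemma}

\begin{proof}
By (P), $\abs{v_{-n}}\to0$. By recurrence there is $r_1>0$ such that
$r(\hat f^{-n}\hat x)\geq r_1$ for infinitely many $n$, which we call
returns. For a return $n$ and any $n'>n$, the map
\[
 \theta_{n,n'}=\iota_{v_{-n'}}^{-1}\circ f^{-(n'-n)}\circ\iota_{v_{-n}}
\]
is holomorphic and univalent on the disc of radius $r_1/\abs{v_{-n}}$, and
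is tangent to the identity at $0$. By Koebe's theorem it tends to the
identity as $n\to\infty$ along returns, uniformly in $n'$. For returns
$n<n'$ we have $\theta_{n,n''}=\theta_{n',n''}\circ\theta_{n,n'}$. Hence
$\theta_{n,n''}$ converges to a univalent map $\theta_n$ as $n''\to\infty$.
On the disc of radius $r_1/(4\abs{v_{-n}})$ the limit in the statement
equals $f^{n+j}\circ\iota_{v_{-n}}\circ\theta_n^{-1}$, where negative powers
of $f$ denote inverse branches. All the assertions follow.
\end{proof}

Define $\tau(\hat x,v)=(\hat f\hat x,v_1)$ and
$a_t(\hat x,v)=(\hat x,e^{-t}v)$. Then
\[
 \psi_j^{\tau\omega}=\psi_{j+1}^\omega,\qquad
 \psi_j^{a_t\omega}(z)=\psi_j^\omega(e^{-t}z).
\]
The maps $\tau$ and $a_t$ commute, and preserve the measure
$\hat m\otimes dv/\abs v$. Put $M(\omega)=\sup_{j\leq0}\abs{v_j}$. Along
almost every $\tau$-orbit, $M$ is nondecreasing from $0$ to $\infty$, and
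$M\circ\tau\leq\Lambda M$. So $\Omega_0=\{M\geq1>M\circ\tau^{-1}\}$ is a
fundamental domain for $\tau$, of measure at most $2\log\Lambda$.

Let $\bP$ be the probability measure on $\Omega$ whose density is
proportional to $2^{-\abs n}$ on $\tau^n\Omega_0$. It is equivalent to
$\hat m\otimes dv/\abs v$. The integral of a $\tau$-invariant function is
the same over any two fundamental domains. Therefore
\begin{equation}\label{eq:ainv}
 \int\Phi\circ a_t\,d\bP=\int\Phi\,d\bP
 \quad\text{for bounded $\tau$-invariant $\Phi$}.
\end{equation}

\subsection{A compact space with an action of $\C$}
The space of leaves need not be compact or locally compact. We therefore
map it into a compact space.

Let $\cJ$ be the manifold of invertible holomorphic $2$-jets of maps
$(\C,0)\to\sph$. For a meromorphic $g$ which is locally injective at $0$,
let $\varrho(g)$ be the largest $\varrho\leq1$ such that $g$ is injective on
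$\D_\varrho$, and put $[g]=(\varrho(g),j^2g)\in(0,1]\times\cJ$. Let
$(\phi_i)$ be a uniformly dense sequence in the set of compactly supported
continuous functions $(0,1]\times\cJ\to[0,1]$. We put $\phi_i[g]=0$ if $0$
is a critical point of $g$.

For each $i$ we have
\begin{equation}\label{eq:cont}
 \phi_i[g\circ h]-\phi_i[g]\to0
 \quad\text{as $\sup_{\D_3}\abs{h(z)-z}\to0$},
\end{equation}
uniformly over meromorphic $g$ on $\C$, for holomorphic $h$. Indeed,
$\abs{\varrho(g\circ h)-\varrho(g)}$ is at most this supremum. If one of the
two terms is nonzero, then the corresponding function is univalent on a
fixed disc and has its $2$-jet in a fixed compact set. Such functions form
a compact family, so the two jets are close.

For a family $(g_j)$ of meromorphic functions on $\C$, let $\Xi((g_j))$ be
the sequence of functions
\[
 y^{(i)}(z)=\sup_j\phi_i[g_j(z+\cdot)],\qquad i\in\N.
\]
Let $Y$ be the closure of the set of all these sequences in
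$C(\C,[0,1])^{\N}$. By \eqref{eq:cont} it is a compact metrizable space.
The group $\C$ acts continuously on it by the translations $T_z$. We also
obtain from \eqref{eq:cont} the following rule.
\begin{itemize}
\item[(C)] Let $(g_j^k)_j$ and $(\tilde g_j^k)_j$ be two sequences of
families, with $\tilde g_j^k=g_j^k\circ h_k$ for $j\geq0$, where the $h_k$
are defined on discs exhausting $\C$ and tend to the identity. Suppose that
the derivatives of the members with $j<0$, if there are any, tend to $0$
locally uniformly and uniformly in $j$. Then the distance between the
images of the two families under $\Xi$ tends to $0$.
\end{itemize}

Write $\Xi(\omega)=\Xi(\psi^\omega)$. This function is $\tau$-invariant. So
by \eqref{eq:ainv} the distribution $\nu$ of $\Xi(a_t\omega)$ under $\bP$
does not depend on $t$.

\subsection{Invariance under real translations}
The next proof uses the method by which Shah obtains unipotent invariance
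for limits of expanding curves \cite[Theorem~3.1]{Sh1}, \cite[\S5]{Sh2}:
one rotates the tangent into a fixed direction, and then shifts the
parameter of the curve.

\begin{proposition}\label{prop:inv}
The measure $\nu$ is invariant under $T_b$ for all $b\in\R$.
\end{proposition}

\begin{proof}
Put $\Xi^+(v)=\Xi((f^j\circ\iota_v)_{j\geq0})$. The maps $\psi_0^\omega$ and
$\iota_v$ have the same $1$-jet, and the family $(\psi_j^\omega)_{j<0}$ is
normal. So by (C) the distance between $\Xi(a_t\omega)$ and
$\Xi^+(e^{-t}v)$ tends to $0$ as $t\to\infty$. Hence $\nu$ is the limit of
the distributions of $\Xi^+(e^{-t}v)$.

Up to a null set, a rectifiable set is a countable union of subsets of
$C^1$ arcs. So by Theorem~\ref{thm:AM} the distribution of $v$ is a
superposition of images of measures $w(s,\rho)\,ds\,d\rho$ under maps
$(s,\rho)\mapsto\rho\gamma'(s)$, where $\gamma$ is a $C^1$ arc parametrized
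by arc length, $\rho\in\R\smallsetminus\{0\}$ and $w$ is integrable. For
fixed $(s,\rho)$, rule (C) shows that the distance between
\[
 T_b\,\Xi^+\bigl(e^{-t}\rho\gamma'(s)\bigr)\quad\text{and}\quad
 \Xi^+\bigl(e^{-t}\rho\gamma'(s+be^{-t}\rho)\bigr)
\]
tends to $0$. Also $w(s-be^{-t}\rho,\rho)\to w(s,\rho)$ in $L^1$. The
proposition follows by dominated convergence.
\end{proof}

By Birkhoff's theorem, for $\nu$-almost every $y$ the limit
\begin{equation}\label{eq:birk}
 \nu_y=\lim_{S\to\infty}\frac1S\int_0^S\delta_{T_sy}\,ds
\end{equation}
exists, and $\nu=\int\nu_y\,d\nu(y)$.

\begin{lemma}\label{lem:notinv}
For $\nu$-almost every $y$, the measure $\nu_y$ is not $\C$-invariant.
\end{lemma}

\begin{proof}
Let $\Sigma\subset J$ be a $\sigma$-compact set of area zero which carries
$m$. Write the part of $(0,1]\times\cJ$ lying over $\Sigma$ as a union of
compact sets $K_1,K_2,\dots$, and let
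\[
 Y_1=\bigcup_l\bigl\{y\in Y: y^{(i)}(0)\geq\tfrac12
 \text{ whenever $\phi_i\geq\tfrac12$ on $K_l$}\bigr\}.
\]
For a leaf $\psi$, the point $T_z\Xi(\psi)$ belongs to $Y_1$ if and only if
the closure of $\{[\psi_j(z+\cdot)]:j\in\Z\}$ meets some $K_l$. In
particular $\nu(Y_1)=1$.

We claim that $T_z\Xi(\psi)\in Y_1$ implies $\psi_j(z)\in\Sigma$ for some
$j$. Otherwise, along a sequence with $\abs j\to\infty$, the $\psi_j$
converge near $z$ to a univalent map which sends $z$ into $J$. By the
definition of a leaf, $j\to+\infty$. By Hurwitz's theorem and the complete
invariance of $J$, we have $\psi_0(z)\in J$. But no subsequence of the
iterates of $f$ is normal near a point of $J$. This proves the claim.

Hence the Borel set $Y_2$ of those $y$ for which $\{z:T_zy\in Y_1\}$ has
area zero also satisfies $\nu(Y_2)=1$. So $\nu_y(Y_1\cap Y_2)=1$ for almost
every $y$. By Fubini's theorem this is impossible for a $\C$-invariant
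probability measure.
\end{proof}

\section{Shearing of leaves through a common point}\label{sec:shear}

\subsection{Two pasts give the same arc}
Let $\bQ$ be the distribution of a pair $(\omega,\tilde\omega)$ obtained as
follows. We choose $v$, and with it the base point $x_0$, according to
$\bP$. Then we choose $\omega$ and $\tilde\omega$ independently, according
to the conditional measure of $\bP$ given $v$. Both marginals of $\bQ$
equal $\bP$. The germ
\[
 h=(\psi_0^\omega)^{-1}\circ\psi_0^{\tilde\omega}
\]
satisfies $h(z)=z+O(z^2)$, and
$\psi_j^{\tilde\omega}=\psi_j^\omega\circ h$ for all $j\geq0$.

\begin{proposition}\label{prop:shear}
For $\bQ$-almost every pair, the Taylor coefficients of $h$ are real.
\end{proposition}

\begin{proof}
We follow Ratner's shearing argument \cite{Ra}. Suppose that the
conclusion fails with probability greater than $2\epsilon>0$. By
Lemma~\ref{lem:notinv} and the theorems of Egorov and Lusin, there is a
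compact set $K\subset Y$ with $\nu(K)>1-\epsilon$ on which the convergence
in \eqref{eq:birk} is uniform, $y\mapsto\nu_y$ is continuous, and no $\nu_y$
is $\C$-invariant.

For each $t$, both $\Xi(a_t\omega)$ and $\Xi(a_t\tilde\omega)$ lie in $K$
with probability at least $1-2\epsilon$. By Fatou's lemma there are a pair
for which $h$ is not real, and a sequence $t_k\to\infty$, such that
\[
 y_k=\Xi(a_{t_k}\omega)\in K,\qquad
 \tilde y_k=\Xi(a_{t_k}\tilde\omega)\in K.
\]
For $j\geq0$ the two magnified leaves differ by
$h_k(z)=e^{t_k}h(e^{-t_k}z)$, which tends to the identity. By (C), after
passing to a subsequence, $y_k$ and $\tilde y_k$ have a common limit
$y\in K$.

For real $s$ write $\im h(s)=cs^l+O(s^{l+1})$, where $c\neq0$ and $l\geq2$.
Put $S_k=e^{t_k(1-1/l)}$. Then $S_k\to\infty$ and $e^{-t_k}S_k\to0$. Fix
$U>0$. For $s=uS_k$ with $0\leq u\leq U$, and for bounded $z$, we have
uniformly
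\[
 h_k'(s)=1+o(1),\qquad h_k(s+z)=\re h_k(s)+icu^l+z+o(1).
\]
On $\D_{2US_k}$, the members of the magnified leaves with $j<0$ have
derivatives $O(e^{-t_k})$. Therefore by (C),
\begin{equation}\label{eq:drift}
 \dist\bigl(T_s\tilde y_k,\;T_{icu^l}T_{\re h_k(s)}\,y_k\bigr)\to0
\end{equation}
uniformly in $u\in[0,U]$.

Let $\Phi\in C(Y)$. We evaluate it at the two points in \eqref{eq:drift}
and integrate over $u$. By the choice of $K$, the first integral tends to
$U\int\Phi\,d\nu_y$. For the second, we cut $[0,U]$ into short intervals,
freeze $cu^l$ on each, and take $\re h_k(s)$ as the new variable. Using the
choice of $K$ again, we obtain
\[
 U\int\Phi\,d\nu_y=\int_0^U\!\!\int\Phi\circ T_{icu^l}\,d\nu_y\,du.
\]
Differentiation in $U$ shows that $\nu_y$ is invariant under $T_{icU^l}$
for all $U>0$. Hence it is $\C$-invariant, which contradicts $y\in K$.
\end{proof}

\subsection{Excluding algebraic leaves}

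\begin{lemma}\label{lem:notalg}
For $\bP$-almost every $\omega$, the leaf $\psi^\omega$ is not algebraic.
\end{lemma}

\begin{proof}
For $\psi=\psi^\omega$ define
\[
 B=\sup_\theta\,\Bigl|\int\theta\,
 d\bigl(\psi_0^*\mu_f-(\psi_0^\dagger)^*\mu_{f^\dagger}\bigr)\Bigr|,
\]
where the supremum is over $\theta\in C_c^\infty(\C)$ with
$\norm{\Delta\theta}_{L^1}\leq1$. This number does not change when $v$ is
multiplied by a nonzero real number. So it is a measurable function of
$\hat x$, and $B\circ\hat f=D\cdot B$. By recurrence $B\in\{0,\infty\}$
almost everywhere.

Suppose that $\Psi_0(\C)$ lies in an irreducible algebraic curve
$Z(\hat x)$, with normalization $(p,q):S\to Z(\hat x)$. Then $\Psi_0$ lifts
to $S$. So $S$ has genus at most one, and the lift omits at most two
points. Since $\kappa$ preserves $Z(\hat x)$, we have $\deg p=\deg q$. Thus
$p^*\mu_f-q^*\mu_{f^\dagger}$ has total mass zero, and it is the Laplacian
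of a continuous function on $S$. This function is bounded, so $B<\infty$.

For almost every such $\hat x$ we therefore have $B=0$, which means that
$Z(\hat x)$ is balanced for $(f,f^\dagger)$. There are finitely many
balanced curves, and $Z(\hat f\hat x)=F(Z(\hat x))$. By recurrence
$Z(\hat x)$ is periodic. By Lemma~\ref{lem:C}, $x_0\in\cC$. But $m(\cC)=0$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Purely unrectifiable sets, and sets of area zero, are preserved by $f$, by
$f^{-1}$ and by countable unions. Given an expanding measure, choose a
completely invariant purely unrectifiable set of maximal measure, and let
$m_0$ be the restriction to it. The remainder vanishes on all purely
unrectifiable sets, and in particular on sets of length zero. Its
absolutely continuous part $m_2$ is invariant, for the same reason. Its
restriction $m_1$ to $\cC$ is invariant, as $f(\cC)\subset\cC$. If anything
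is left, then after normalization it is a measure $m$ as in
\S\ref{sec:flow}.

By Proposition~\ref{prop:shear}, Lemma~\ref{lem:notalg} and
Proposition~\ref{prop:unique}, we have $\omega=\tilde\omega$ for
$\bQ$-almost every pair. Since $\bP$ is equivalent to
$\hat m\otimes dv/\abs v$, it follows that $x_0$ determines $\hat x$ almost
surely. In other words, $f$ is invertible modulo $m$-null sets.

Restricting $m$ to an invariant set, we may assume that
$\bar\chi>3\epsilon$ almost everywhere, for some $\epsilon>0$. The function
$\log\norm{Df}$ is bounded above, so by the ergodic theorem it is
integrable, and $\bar\chi$ is a limit almost everywhere. Choose $c>0$ such
that
\[
 \dist(x,y)\leq c\norm{Df(x)}\implies
 \dist(f(x),f(y))\geq e^{-\epsilon}\norm{Df(x)}\dist(x,y).
\]
By Ma\~n\'e's lemma \cite[Lemma~2]{Ma}, the integrability of $\log\norm{Df}$
provides a countable partition $\cP$ of finite entropy with
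$\diam\cP(x)\leq c\norm{Df(x)}$ almost everywhere. Let
$\cP_n=\bigvee_{j<n}f^{-j}\cP$. For almost every $x$ and all large $n$,
\begin{equation}\label{eq:cell}
 \cP_n(x)\subset B(x,e^{-\epsilon n}).
\end{equation}
So $\cP$ is a one-sided generator of finite entropy for an invertible
transformation, and the entropy of $m$ is zero. By the
Shannon--McMillan--Breiman theorem, $m(\cP_n(x))=e^{-o(n)}$ almost
everywhere. By \eqref{eq:cell}, $m$ is carried by a set of Hausdorff
dimension zero. Such a set is purely unrectifiable, and this contradiction
proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} G. Alberti and A. Marchese, \emph{On the differentiability of
Lipschitz functions with respect to measures in the Euclidean space},
Geom. Funct. Anal. \textbf{26} (2016).

\bibitem{As} M. Aspenberg, \emph{The Collet--Eckmann condition for rational
functions on the Riemann sphere}, Math. Z. \textbf{273} (2013).

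\bibitem{ABC} A. Avila, X. Buff and A. Ch\'eritat, \emph{Siegel disks with
smooth boundaries}, Acta Math. \textbf{193} (2004).

\bibitem{Bu} D. Burguet, \emph{SRB measures for $C^\infty$ surface
diffeomorphisms}, Invent. Math. \textbf{235} (2024).

\bibitem{CD} S. Cantat and R. Dujardin, \emph{Some rigidity results for
polynomial automorphisms of $\C^2$}, arXiv:2411.10339.

\bibitem{DR} G. De Philippis and F. Rindler, \emph{On the structure of
$\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184}
(2016).

\bibitem{DPU} M. Denker, F. Przytycki and M. Urba\'nski, \emph{On the
transfer operator for rational functions on the Riemann sphere}, Ergodic
Theory Dynam. Systems \textbf{16} (1996).

\bibitem{Er} A. Eremenko, \emph{Invariant curves and semiconjugacies of
rational functions}, Fund. Math. \textbf{219} (2012).

\bibitem{ES} A. Eremenko and S. van Strien, \emph{Rational maps with real
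multipliers}, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem{Fa} P. Fatou, \emph{Sur les \'equations fonctionnelles}, Bull. Soc.
Math. France \textbf{48} (1920).

\bibitem{Ha} D. H. Hamilton, \emph{Length of Julia curves}, Pacific J. Math.
\textbf{169} (1995).

\bibitem{Le} G. M. Levin, \emph{Symmetries on Julia sets}, Math. Notes
\textbf{48} (1990).

\bibitem{LM} M. Lyubich and Y. Minsky, \emph{Laminations in holomorphic
dynamics}, J. Differential Geom. \textbf{47} (1997).

\bibitem{Ma} R. Ma\~n\'e, \emph{A proof of Pesin's formula}, Ergodic Theory
Dynam. Systems \textbf{1} (1981).

\bibitem{PRL} F. Przytycki and J. Rivera-Letelier, \emph{Statistical
properties of topological Collet--Eckmann maps}, Ann. Sci. \'Ecole Norm.
Sup. \textbf{40} (2007).

\bibitem{PRS} F. Przytycki, J. Rivera-Letelier and S. Smirnov,
\emph{Equivalence and topological invariance of conditions for non-uniform
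hyperbolicity in the iteration of rational maps}, Invent. Math.
\textbf{151} (2003).

\bibitem{PR} F. Przytycki and S. Rohde, \emph{Porosity of Collet--Eckmann
Julia sets}, Fund. Math. \textbf{155} (1998).

\bibitem{PU} F. Przytycki and M. Urba\'nski, \emph{Conformal fractals:
ergodic theory methods}, Cambridge University Press, 2010.

\bibitem{Ra} M. Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of
Math. \textbf{134} (1991).

\bibitem{Sh1} N. A. Shah, \emph{Limiting distributions of curves under
geodesic flow on hyperbolic manifolds}, Duke Math. J. \textbf{148} (2009).

\bibitem{Sh2} N. A. Shah, \emph{Equidistribution of expanding translates of
curves and Dirichlet's theorem on Diophantine approximation}, Invent. Math.
\textbf{177} (2009).

\end{thebibliography}

\end{document}
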